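\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{Ex}[equation]{Example}
\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}\newcommand{\La}{\Lambda}
\newcommand{\ba}{\backslash}\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathcal F}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\op}{\operatorname}
\newcommand{\sk}{\op{sk}}\newcommand{\pr}{\op{pr}}
\newcommand{\SL}{\op{SL}}\newcommand{\PSL}{\op{PSL}}\newcommand{\SO}{\op{SO}}
\newcommand{\ii}{\mathrm i}\newcommand{\Gb}{\overline\Gamma}
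\newcommand{\Ht}{\mathsf H}

\begin{document}
\title[Skinning measures and counting]{Anosov groups: skinning measures and counting in homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a Zariski dense Borel Anosov subgroup of a connected semisimple real algebraic group $G$. For every affine symmetric space $H\ba G$ and every point $x$ in it, we prove that the number of points of $x\Ga$ in the ball of radius $T$, divided by $e^{\delta T}$, converges to a fixed multiple of the skinning constant of $x$, finite or not. We prove the corresponding statement for the orbit of an arbitrary vector in an irreducible representation, with no condition on its stabilizer, and there we allow relatively Anosov groups. Both results extend to suitable non-minimal parabolic subgroups. For Hitchin groups the skinning constant is finite almost everywhere. On the other hand, a discrete orbit of an Anosov group in an affine symmetric space can grow arbitrarily fast.
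\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a connected semisimple real algebraic group, and let $\Ga<G$ be discrete and Zariski dense. Given a point $x$ of a homogeneous space $H\ba G$ and a growing family of balls $B_T$, the orbital counting problem asks for the asymptotic behavior of
\begin{equation}\label{count}
\#(x\Ga\cap B_T)\qquad\text{as }T\to\infty .
\end{equation}
For a lattice $\Ga$ and a symmetric subgroup $H$, it was solved by Duke-Rudnick-Sarnak \cite{DRS} and Eskin-McMullen \cite{EM} when $(\Ga\cap H)\ba H$ has finite volume. Eskin-Mozes-Shah \cite{EMS} treated many non-symmetric $H$ using unipotent flows. In infinite covolume and rank one, Oh and Shah \cite{OS} found that this volume should be replaced by a Patterson-Sullivan mass, the \emph{skinning constant}, and they obtained the asymptotic for geometrically finite groups whenever it is finite (see also \cite{MO}, \cite{PP}).

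For Anosov groups in higher rank and non-compact $H$, the known results need a compactness assumption. Edwards, Lee and Oh \cite[Theorem 1.10]{ELO} assume that the $H$-orbit is \emph{uniformly proper}, which forces the skinning measure to have compact support. They also require the maximal growth direction of $\Ga$ to be a polar direction of $H\ba G$. Carvajales (\cite{C1}, \cite{C2}) treats two families of symmetric spaces, for base points that are in general position with the whole limit set. It is pointed out in \cite[Remark 1.11]{ELO} that finiteness of the skinning constant does not appear to suffice for the method there, because the Bowen-Margulis-Sullivan measure of the Weyl chamber flow is infinite. The recent counting theorems of \cite{CZZZ} and \cite{ELO2} concern elements of $\Ga$, not orbits in $H\ba G$.

We show that finiteness of the skinning constant is both necessary and sufficient for the expected asymptotic in \eqref{count}. This holds in any rank, for all affine symmetric spaces and all orbits in irreducible representations.

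Fix a Cartan decomposition $G=K\exp(\fa^+)K$, with Cartan projection $\mu$, simple roots $\Pi$, opposition involution $\ii$, and the Killing norm on $\fa$. Let $\emptyset\ne\theta=\ii\theta\subset\Pi$. A finitely generated $\Ga$ is \emph{$\theta$-Anosov} if $\alpha(\mu(\ga))\ge c|\ga|-C$ for some $c,C>0$ and all $\alpha\in\theta$, $\ga\in\Ga$. The groups studied in \cite{ELO} are the $\Pi$-Anosov (or Borel Anosov) groups, and they are $\theta$-Anosov for every $\theta$. We call $\varphi\in\fa^*$ \emph{critical} if $\sum_{\ga}e^{-s\varphi(\mu(\ga))}$ has abscissa of convergence $1$. A critical form in the span of the fundamental weights indexed by $\theta$ has a Patterson-Sullivan probability measure $\nu_\varphi$ on the limit set $\La\subset\F=G/P_\theta$.

\medskip
\noindent{\bf Counting in affine symmetric spaces.}
Let $H$ be an open subgroup of the fixed group of an involution $\sigma$ of $G$, with $H\ba G$ non-compact. After the usual choices (Section \ref{sec.sym}), we have $G=H\mathcal W\exp(\fb^+)K$, where $\fb=\{v\in\fa:\sigma v=-v\}$, $\fb^+=\fb\cap\fa^+$, and $\mathcal W\subset K$ is finite. Let $b:H\ba G\to\fb^+$ be the resulting polar projection and $\pi:\fa\to\fb$ the orthogonal projection. Set
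$$\theta=\theta_H:=\{\alpha\in\Pi:\alpha|_\fb\neq0\}.$$
Let $\Ga$ be $\theta$-Anosov. Among the critical forms which factor through $\pi$, let $\varphi$ be the one of least norm, and put $\delta=\|\varphi\|$.

For $x\in H\ba G$, let $\F_x\subset\F$ be the union of the open orbits of the stabilizer of $x$ in $G$, and let $\Ga_x$ be its stabilizer in $\Ga$. For $\xi=kP_\theta\in\F_x$ with $k\in K$, the limit
$$b(x,\xi)=\lim_{t\to\infty}\big(b(xk\exp tv)-tv\big)$$
exists and is independent of $v\in\op{int}\fb^+$. The measure $e^{-\varphi(b(x,\xi))}d\nu_\varphi(\xi)$ is $\Ga_x$-invariant, and the skinning constant of $x$ is
$$\sk_\Ga(x):=\int_{\Ga_x\ba(\La\cap\F_x)}e^{-\varphi(b(x,\xi))}\,d\nu_\varphi(\xi)\ \in(0,\infty].$$

\begin{thm}\label{m1}
Let $\Ga<G$ be a Zariski dense $\theta_H$-Anosov subgroup. There exists $c>0$ such that for every $x\in H\ba G$,
$$\lim_{T\to\infty}e^{-\delta T}\,\#\{y\in x\Ga:\|b(y)\|\le T\}=c\cdot\sk_\Ga(x).$$
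\end{thm}

The orbit is not assumed to be discrete; when $\sk_\Ga(x)<\infty$, this is part of the conclusion. The limit set may cross the non-open orbits, $\Ga_x$ may be infinite, and $\fb^+$ may lie in a wall of $\fa^+$ or miss the limit cone of $\Ga$. Theorem \ref{sym} adds equidistribution and a version for relatively Anosov groups.

\begin{rmk}
If $\fa=\fb$, then up to normalization $\sk_\Ga(x)$ is the sum over the open orbits of the skinning constants of \cite{ELO}. If $r_0=\dim\fb$ is less than $r=\dim\fa$, then \cite[Theorem 1.10]{ELO} has an additional factor $T^{(r_0-r)/2}$, while Theorem \ref{m1} has none. There is no conflict: in that case the hypotheses there force the limit to be zero (Remark \ref{poly}).
\end{rmk}

\noindent{\bf Counting in linear representations.}
Let $V$ be an irreducible real representation of $G$, written as a right action, with highest restricted weight $\chi\ne0$ and a $K$-invariant norm. Let $\pr:V\to V^\chi$ be the projection to the highest weight space, and set $|v|_\xi=\|\pr(vk)\|$ for $\xi=kP_\theta$. Here $\theta$ is assumed to contain every $\alpha\in\Pi$ with $\langle\chi,\alpha\rangle\ne0$. Let $\delta>0$ be such that $\varphi=\delta\chi$ is critical, and put
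$$\sk_\Ga(v):=\int_{\Ga_v\ba\{\xi\in\La:\,|v|_\xi>0\}}|v|_\xi^{-\delta}\,d\nu_\varphi(\xi)\ \in(0,\infty].$$

\begin{thm}\label{m2}
Let $\Ga<G$ be Zariski dense and $\theta$-Anosov or relatively $\theta$-Anosov. There exists $c>0$ such that for every non-zero $v\in V$,
$$\lim_{T\to\infty}T^{-\delta}\,\#\{w\in v\Ga:\|w\|\le T\}=c\cdot\sk_\Ga(v).$$
If $\dim V^\chi=1$, for instance if $G$ is split, the balls may be defined by any norm on $V$, with $c$ depending on the norm.
\end{thm}

The stabilizer of $v$ in $G$ is arbitrary; it need not be symmetric, spherical or reductive. Theorem \ref{lin} is a more general statement, for transverse groups.

\medskip
\noindent{\bf Example.}
The monodromy group $\Ga<\op{Sp}_4(\mathbb Z)$ of the mirror quintic family is Zariski dense and thin \cite{BT}, and it is relatively Anosov with limit set in $\mathbb P(\R^4)$ \cite{Fi}. Let $v\in\mathbb Z^4$ be the vanishing cycle at the conifold point. Then $\sk_\Ga(v)<\infty$ by Example \ref{cusp}, so the number of vanishing cycles of norm at most $T$ is asymptotic to a positive multiple of $T^\delta$.

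\medskip
\noindent{\bf Finiteness of the skinning constant.}
Extend $\fa$ to a Cartan subalgebra of $\fg_\C$ with a compatible order, and extend $\varphi$ by zero on its compact part. We say that $\varphi$ is \emph{small} if $\varphi(\alpha^\vee)<1$ for every simple coroot $\alpha^\vee$ of $\fg_\C$. For split $G$, this means that all coordinates of $\varphi$ in the basis of fundamental weights are less than $1$.

\begin{thm}\label{m3}
In the setting of Theorem \ref{m1}, or of Theorem \ref{m2} with $\dim V^\chi=1$, suppose that $\varphi$ is small. Then the skinning constant is finite at almost every point of every $K$-orbit in $H\ba G$, respectively in $V-\{0\}$.

If $\Ga$ is a Zariski dense Hitchin subgroup of $\PSL_n(\R)$ with $n\ge3$, or its preimage in $\SL_n(\R)$, then $\varphi$ is small for every $H$ and every $V$.
\end{thm}

So for these Hitchin groups \eqref{count} has an exact asymptotic at almost every point of every affine symmetric space, and of every $G$-orbit in an irreducible representation. In particular, almost every orbit of a symmetric subgroup in $\Ga\ba G$ is closed. The skinning measure is often not compactly supported here. In $\SO(p,n-p)\ba\SL_n(\R)$, for instance, this happens for almost every quadratic form that takes both signs on the limit curve.

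For a convex cocompact subgroup of $\SO(n,1)$, every closed orbit of a symmetric subgroup has finite skinning constant \cite{OS}. This fails in higher rank, so ``almost every orbit'' cannot in general be replaced by ``every discrete orbit''.

\begin{thm}\label{m4}
Let $G=\PSL_2(\R)\times\PSL_2(\R)$ and let $H$ be the diagonal. There is a Zariski dense Borel Anosov subgroup $\Ga<G$ such that for every increasing function $f:\R_{>0}\to\R$, some $x\in H\ba G$ satisfies
$$f(T)\le\#\{y\in x\Ga:\|b(y)\|\le T\}<\infty\qquad\text{for all large }T.$$
\end{thm}

Proposition \ref{crit} gives a further finiteness criterion, in terms of the orbit points which stay away from the limit set. We do not obtain error terms, or an asymptotic formula when the skinning constant is infinite.

\medskip
\noindent{\bf On the proofs.}
As in \cite{OS} and \cite{PP}, we split the count into a compact part and a tail. The compact part is evaluated by known equidistribution theorems for elements of $\Ga$. The new step is the bound for the tail, which uses neither mixing nor the Bowen-Margulis-Sullivan measure. Following the idea of Sullivan's shadow lemma \cite{Su}, we attach to each orbit point a subset of $\La$. We measure it with the skinning measure, so that a point of height $t$ has a shadow of mass comparable to $e^{-t}$. If two shadows meet, then apart from boundedly many exceptions one of the two points is much higher than the other. Hence shadows of the same height have bounded overlap, and any part of the orbit is controlled by the skinning mass of its shadows. Theorem \ref{m3} is deduced from a bound on singularities of divisors in flag varieties, due to Pasquier \cite{Pa} and Smirnov \cite{Sm}.

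\medskip
\noindent{\bf Organization.}
Section \ref{sec.ps} states the results we use about transverse groups. Section \ref{sec.sk} defines skinning measures, and Section \ref{sec.sh} proves the tail bound. Theorems \ref{m2} and \ref{m1} are proved in Sections \ref{sec.lin} and \ref{sec.sym}, and Theorems \ref{m3} and \ref{m4} in Section \ref{sec.fin}.

\section{Transverse subgroups and Patterson-Sullivan measures}\label{sec.ps}
Let $P=MAN$ be the minimal parabolic subgroup for which $\op{Lie}N$ is the sum of the positive root spaces, and let $w_0\in K$ represent the longest Weyl element. Fix $\emptyset\neq\theta=\ii\theta\subset\Pi$. Let $p_\theta$ be the orthogonal projection onto $\fa_\theta=\bigcap_{\alpha\in\Pi-\theta}\ker\alpha$. Put $\mu_\theta=p_\theta\circ\mu$ and $\fa_\theta^+=\fa_\theta\cap\fa^+$, and let $\fa_\theta^*$ be the space of linear forms on $\fa$ which factor through $p_\theta$. Let $P_\theta\supset P$ be the parabolic subgroup with Levi factor $Z_G(\fa_\theta)$, and fix a Riemannian distance $d$ on $\F=G/P_\theta$.

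For each $g\in G$, choose a decomposition $g=k_g\exp(\mu(g))l_g$ with $k_g,l_g\in K$, and set $\xi_g=k_gP_\theta$. If $\alpha(\mu(g))>0$ for all $\alpha\in\theta$, then $\xi_g$ does not depend on the choice, and $\xi_{g^{-1}}=l_g^{-1}w_0P_\theta$. The Iwasawa cocycle is $\beta(g,kP_\theta)=p_\theta(a)$, where $k\in K$ and $gk\in K\exp(a)N$.

\begin{Def}
A discrete subgroup $\Ga$ is \emph{$\theta$-transverse} if $\min_{\alpha\in\theta}\alpha(\mu(\ga))\to\infty$ as $\ga\to\infty$ in $\Ga$, and distinct points of its limit set
$$\La=\{\lim\xi_{\ga_n}:\ga_n\to\infty\text{ in }\Ga\}$$
are in general position.
\end{Def}

The $\theta$-Anosov and relatively $\theta$-Anosov groups are $\theta$-transverse. From now on, $\Ga$ is Zariski dense and $\theta$-transverse. We compactify it to $\Gb=\Ga\cup\La$, where $\ga_n\to\xi$ means that $\ga_n\to\infty$ and $\xi_{\ga_n}\to\xi$. Then $\Ga$ acts minimally on $\La$, and it acts on $\Gb$ as a convergence group: if $g_n\to a\in\La$ and $g_n^{-1}\to a'\in\La$, then $g_nz\to a$ uniformly on compact subsets of $\Gb-\{a'\}$ (\cite{KLP}, \cite{CZZ}, \cite[Section 2]{BCZZ}). By compactness, for each $\e>0$, all but finitely many $g\in\Ga$ satisfy
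\begin{equation}\label{conv}
d(g\xi,\xi_g)<\e\quad\text{or}\quad d(\xi,\xi_{g^{-1}})<\e\qquad\text{for each }\xi\in\La .
\end{equation}

Let $\varphi\in\fa_\theta^*$ be critical; in particular $\varphi(\mu(\ga))\to\infty$ as $\ga\to\infty$. There is a probability measure $\nu=\nu_\varphi$ on $\La$ with
\begin{equation}\label{conf}
\nu(\ga E)=\int_Ee^{-\varphi(\beta(\ga,\xi))}\,d\nu(\xi)\qquad(\ga\in\Ga,\ E\subset\La\text{ Borel})
\end{equation}
\cite{CZZ}. It has full support by minimality. Write $\bar\nu=\nu_{\varphi\circ\ii}$. The pair $(\nu,\bar\nu)$ defines a Bowen-Margulis-Sullivan measure $m_\varphi$ for a one-parameter flow on $\Ga\ba(\La^{(2)}\times\R)$, where $\La^{(2)}$ is the set of pairs of distinct points. We say that $\varphi$ has \emph{finite BMS measure} if $\sum_\ga e^{-\varphi(\mu(\ga))}=\infty$ and the total mass $|m_\varphi|$ is finite. If $\Ga$ is $\theta$-Anosov or relatively $\theta$-Anosov, this holds for every critical $\varphi\in\fa_\theta^*$ (\cite{S2}, \cite{BCZZ}, \cite{KO}).

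We use three known results. Below, $D_z$ is the Dirac mass at $z$.

\begin{thm}[\cite{S1}, \cite{BCZZ}, \cite{CZZZ}]\label{eq1}
If $\varphi$ is critical with finite BMS measure, then, weakly on $\Gb\times\Gb$,
$$\lim_{T\to\infty}e^{-T}\sum_{\varphi(\mu(\ga))\le T}D_\ga\otimes D_{\ga^{-1}}=\frac{\nu\otimes\bar\nu}{|m_\varphi|}.$$
\end{thm}

We recall how this form follows from \cite[Theorems 1.3 and 1.5]{BCZZ}, whose non-arithmeticity hypothesis holds by \cite{Be}. Those theorems give equidistribution of the fixed point pairs of loxodromic elements ordered by $\varphi$-period, with limit $|m_\varphi|^{-1}e^{\mathcal G}\nu\otimes\bar\nu$ on $\La^{(2)}$, where $\mathcal G$ is the Gromov product. Away from the diagonal, $\varphi(\mu(\ga))$ equals the period plus $\mathcal G+o(1)$, which gives the statement there. Near a diagonal point $(\xi,\xi)$, choose $g\in\Ga$ with $g\xi\ne\xi$ and replace $\ga$ by $g\ga$, using \eqref{conf} and $\mu_\theta(g\ga)=\mu_\theta(\ga)+\beta(g,\xi_\ga)+o(1)$.

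\begin{thm}[Sambarino {\cite[Theorem A]{S2}} and the discussion following it]\label{hyp}
Let $\Ga$ be $\theta$-Anosov. The forms in $\fa_\theta^*$ with abscissa of convergence at most $1$ make up a closed strictly convex set $\mathcal D$. Its boundary $\mathcal Q$ is the set of critical forms, and is an analytic hypersurface. Each $\varphi\in\mathcal Q$ is positive on the non-zero vectors of the asymptotic cone $\mathcal L_\theta\subset\fa_\theta^+$ of $\mu_\theta(\Ga)$. The measure $\nu_\varphi$ is unique and depends continuously on $\varphi$. Finally, $T_\varphi\mathcal Q=\{\eta:\eta(u)=0\}$ for a vector $u=u_\varphi\in\op{int}\mathcal L_\theta$ with $\varphi(u)=1$.
\end{thm}

Here $u_\varphi$ is the direction in which $\varphi$ is tangent to the growth indicator of $\Ga$. Given $\varphi\in\mathcal Q$, we write
\begin{equation}\label{tz}
\mu_\theta(\ga)=t_\ga u_\varphi+z_\ga,\qquad t_\ga=\varphi(\mu(\ga)),\quad z_\ga\in\fa_0:=\fa_\theta\cap\ker\varphi .
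\end{equation}

\begin{thm}[Edwards-Lee-Oh]\label{eq2}
Let $\Ga$ be $\theta$-Anosov and $\varphi\in\mathcal Q$. There is a positive multiple $J$ of a Gaussian density on $\fa_0$ such that, vaguely on $\Gb\times\Gb\times\R\times\fa_0$,
$$\lim_{T\to\infty}e^{-T}\sum_{\ga\in\Ga}D_\ga\otimes D_{\ga^{-1}}\otimes D_{t_\ga-T}\otimes D_{z_\ga/\sqrt T}=\nu\otimes\bar\nu\otimes e^t\,dt\otimes J(z)\,dz .$$
\end{thm}

This is \cite[Theorem 1.1(1)]{ELO2}, in the form for general directions proved in Section 4 of that paper. Its local mixing hypothesis is verified in \cite{CS} for $\theta=\Pi$ and in \cite[Proposition A.1]{ELO3} in general. We need it only for Euclidean balls in $\fb$.

\section{Skinning measures}\label{sec.sk}
Representations of $G$ are real, finite dimensional, and written as right actions. A vector $v$ has weight $\lambda\in\fa^*$ if $v\exp a=e^{\lambda(a)}v$ for all $a\in\fa$. With this convention, the root space of $\alpha$ sends weight $\lambda$ to weight $\lambda-\alpha$.

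\begin{Def}
A weight $\chi\in\fa_\theta^*$ of $V$ is \emph{leading} if, for every other weight $\lambda$, there is $\alpha\in\theta$ with $\chi-\lambda\ge\alpha$ on $\fa^+$.
\end{Def}

A leading weight is dominant. If $V$ is irreducible and its highest weight $\chi$ lies in $\fa_\theta^*$, then $\chi$ is leading: $V$ is generated from $V^\chi$ by the simple root spaces, and those with $\alpha\notin\theta$ annihilate $V^\chi$. Leading weights add under tensor products.

Let $V$ have leading weight $\chi$ and a $K$-invariant norm, and let $\pr:V\to V^\chi$ be the $A$-equivariant projection. Since $V^\chi$ is the top eigenspace of any element of $\op{int}\fa_\theta^+$, the map $\pr$ commutes with $K\cap P_\theta$. So we can define seminorms
$$|v|_\xi=\|\pr(vk)\|\quad(\xi=kP_\theta,\ k\in K),\qquad |v|=\max_{\xi\in\F}|v|_\xi .$$

\begin{lem}\label{basic}
For $v\in V$, $g\in G$ and $\xi\in\F$:
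\begin{enumerate}
\item $|vg|_\xi=e^{\chi(\beta(g,\xi))}|v|_{g\xi}$;
\item $e^{\chi(\mu(g))}|v|_{\xi_g}\le|vg|\le e^{\chi(\mu(g))}|v|$;
\item $e^{-\chi(\mu(g))}vg=\pr(vk_g)l_g+O\big(\|v\|e^{-\min_{\alpha\in\theta}\alpha(\mu(g))}\big)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $gk=k'\exp(a)n\in KAN$. As $\op{Lie}N$ lowers weights, $\pr(vgk)=e^{\chi(a)}\pr(vk')$, which is (1). Taking $\xi=l_g^{-1}P_\theta$ gives the first inequality in (2). The second follows from (1) and the bound $\chi(\beta(g,\xi))\le\chi(\mu(g))$, valid for dominant $\chi$. For (3), decompose $vk_g$ into weight vectors.
\end{proof}

By (1), the kernel of $|\cdot|$ is $G$-invariant. Hence $|\cdot|$ is a norm if $V$ is irreducible.

In the rest of this section and the next, we fix representations $V_1,\dots,V_m$ with leading weights $\chi_1,\dots,\chi_m$, and real numbers $s_1,\dots,s_m$ such that
$$\varphi=\sum_js_j\chi_j\quad\text{is critical.}$$
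Let $\mathcal Y$ be the $G$-space of all $y=(y_j)\in\prod_jV_j$ with $|y_j|>0$ for every $j$. For $y\in\mathcal Y$, set
$$\F_y=\{\xi\in\F:|y_j|_\xi>0\text{ for all }j\},\qquad\La_y=\La\cap\F_y,\qquad U_y=\Ga\cup\La_y,$$
$$h(y)=\sum_js_j\log|y_j|,\qquad h(y,\xi)=\sum_js_j\log|y_j|_\xi\quad(\xi\in\F_y).$$
We call $h(y)$ the height of $y$. The set $U_y$ is open in $\Gb$.

\begin{lem}\label{proper}
The set $\La_y$ is non-empty. Any subgroup $\Delta<\Ga$ which fixes $y$ acts properly discontinuously on $U_y$.
\end{lem}
\begin{proof}
Let $kP_\theta\in\La$. The function $g\mapsto\bigotimes_j\pr(y_jgk)$ is regular and not identically zero on $G$, so it is non-zero at some $\ga\in\Ga$. Then $\ga kP_\theta\in\La_y$.

The set $U_y$ is $\Delta$-invariant by Lemma \ref{basic}(1). For $g\in\Delta$, Lemma \ref{basic}(2) gives $e^{\chi_j(\mu(g))}|y_j|_{\xi_g}\le|y_j|$. If a sequence in $\Delta$ converged to a point of $\La_y$, then each $\chi_j\circ\mu\ge0$ would be bounded along it, and so would $\varphi\circ\mu$. This is impossible. Thus $\Delta$ has no accumulation point in $U_y$, and the claim follows from the convergence property.
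\end{proof}

The \emph{skinning measure} of $y$ is the measure $d\nu_y(\xi)=e^{-h(y,\xi)}d\nu(\xi)$ on $\La_y$. By \eqref{conf} and Lemma \ref{basic}(1),
\begin{equation}\label{equiv}
\nu_y(\ga E)=\nu_{y\ga}(E)\qquad(\ga\in\Ga,\ E\subset\La_{y\ga}).
\end{equation}
In particular $\nu_y$ is invariant under any $\Delta$ as above. By properness, there is a continuous $\varrho:U_y\to[0,1]$ with $\sum_{g\in\Delta}\varrho(gz)=1$ for all $z$, whose support meets $\Delta E$ in a compact set for every compact $E\subset U_y$.

\begin{Def}\label{defsk}
The \emph{skinning constant} is $\sk(y,\Delta)=\int_{\La_y}\varrho\,d\nu_y\in(0,\infty]$.
\end{Def}

It does not depend on $\varrho$. This is the meaning of the integrals over quotients in the introduction.

\section{Shadows and the tail of the count}\label{sec.sh}
\begin{lem}\label{ball}
There exist $\e_0,R>0$, depending only on $\La$ and the $V_j$, such that for every $y\in\mathcal Y$ we can choose $\zeta(y)\in\La$ with
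$$|y_j|_\xi\ge e^{-R}|y_j|\qquad\text{for all $j$ and all $\xi\in\F$ with }d(\xi,\zeta(y))<2\e_0 .$$
\end{lem}
\begin{proof}
We may normalize $|y_j|=1$ and work modulo the kernels of the seminorms $|\cdot|$, so that $y$ ranges over a compact set. The function $\max_{\xi\in\La}\min_j|y_j|_\xi$ is continuous in $y$, and positive by Lemma \ref{proper}. So it is at least $2e^{-R}$ for some $R$. Uniform continuity of $(y,\xi)\mapsto|y_j|_\xi$ gives $\e_0$.
\end{proof}

Put $O(y)=\{\xi\in\La:d(\xi,\zeta(y))<\e_0\}$. Let $R'=R\sum_j|s_j|$, and let $c_1>0$ be the infimum of the $\nu$-measures of $\e_0$-balls centered in $\La$. Lemmas \ref{ball} and \ref{basic}(2) give, for all $y\in\mathcal Y$ and $g\in G$,
\begin{gather}
\nu_y(O(y))\ge c_1e^{-R'}e^{-h(y)},\label{mass}\\
h(yg)\ge h(y)+\varphi(\mu(g))-R'\qquad\text{if }d(\xi_g,O(y))<\e_0.\label{up}
\end{gather}
Let $S_0\subset\Ga$ be the finite set where \eqref{conv} fails for $\e=\e_0$. If $g\in\Ga-S_0$ and $O(y)\cap gO(yg)\neq\emptyset$, then \eqref{conv} gives
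\begin{equation}\label{alt}
d(\xi_g,O(y))<\e_0\qquad\text{or}\qquad d(\xi_{g^{-1}},O(yg))<\e_0 .
\end{equation}

Now fix $y\in\mathcal Y$, a subgroup $\Delta<\Ga$ fixing $y$, and $\varrho$ as above. The \emph{shadow} of $\ga\in\Ga$ is
$$O_\ga=\ga\,O(y\ga)\subset\La_y .$$
Note that $O_{g\ga}=gO_\ga$ for $g\in\Delta$.

\begin{prop}\label{upper}
There is $C>0$, independent of $y$ and $\Delta$, such that for every left $\Delta$-invariant set $\Sigma\subset\Ga$ and every $T\in\R$,
$$\#\{\Delta\ga\in\Delta\ba\Sigma:h(y\ga)\le T\}\le Ce^T\int_{\bigcup_{\ga\in\Sigma}O_\ga}\varrho\,d\nu_y .$$
\end{prop}
\begin{proof}
For $n\in\mathbb Z$, let $\Sigma_n=\{\ga\in\Sigma:n-1<h(y\ga)\le n\}$. Let $S$ be the finite set consisting of $S_0$ and of all $g\in\Ga$ with $\varphi(\mu(g))\le R'+1$ or $\varphi(\mu(g^{-1}))\le R'+1$.

Suppose that $\ga,\ga g\in\Sigma_n$ and $O_\ga\cap O_{\ga g}\ne\emptyset$. Then $O(y\ga)\cap gO(y\ga g)\ne\emptyset$. If $g\notin S$, we apply \eqref{alt} to $y\ga$. By \eqref{up}, the first alternative gives $h(y\ga g)>h(y\ga)+1$, and the second gives $h(y\ga)>h(y\ga g)+1$. Both are impossible, so $g\in S$. Thus each point lies in at most $\#S$ of the shadows $O_\ga$ with $\ga\in\Sigma_n$.

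By \eqref{equiv} and \eqref{mass}, $\nu_y(O_\ga)\ge c_1e^{-R'-n}$ for $\ga\in\Sigma_n$. Unfolding, we get
\begin{align*}
c_1e^{-R'-n}\,\#(\Delta\ba\Sigma_n)&\le\sum_{\Delta\ga\in\Delta\ba\Sigma_n}\nu_y(O_\ga)
=\int\varrho\sum_{\ga\in\Sigma_n}\mathbf 1_{O_\ga}\,d\nu_y\\
&\le\#S\int_{\bigcup_{\ga\in\Sigma}O_\ga}\varrho\,d\nu_y .
\end{align*}
Summing over $n\le T+1$ proves the claim, with $C=5e^{R'}\#S/c_1$.
\end{proof}

\begin{lem}\label{far}
Let $E\subset\La_y$ be compact, and let $E'$ be a compact neighborhood of $E$ in $U_y$. There is $T_0$ such that $O_\ga\cap\Delta E=\emptyset$ whenever $\ga\in\Ga-\Delta E'$ and $h(y\ga)>T_0$.
\end{lem}
\begin{proof}
Suppose $\ga\notin\Delta E'$ and $O_\ga$ meets $\Delta E$; we bound $h(y\ga)$. After multiplying $\ga$ on the left by an element of $\Delta$, there is $\xi\in O(y\ga)$ with $\ga\xi\in E$. Since $E'$ is a neighborhood of $E$ in $\Gb$, there is $0<\e<\e_0$ such that $d(\xi_\ga,E)\ge\e$ for all but finitely many $\ga\notin E'$. So, with finitely many exceptions, \eqref{conv} gives $d(\xi,\xi_{\ga^{-1}})<\e_0$. Then \eqref{up}, applied to $y\ga$ and $\ga^{-1}$, gives
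$$h(y\ga)\le h(y)-\varphi(\mu(\ga^{-1}))+R'.$$
The right side is bounded above on $\Ga$.
\end{proof}

The next theorem reduces counting in $\Delta\ba\Ga$ to counting in compact subsets of $U_y$.

\begin{thm}\label{transfer}
Let $Z$ be a compact metric space. Let $\Ht:\Ga\to\R$ and $p:\Ga\to Z$ be left $\Delta$-invariant, with $\Ht(\ga)\ge h(y\ga)-C_0$ for some constant $C_0$. Suppose that for some finite non-zero measure $\lambda$ on $Z$,
\begin{equation}\label{vague}
e^{-T}\sum_{\ga\in\Ga,\ \Ht(\ga)\le T}D_\ga\otimes D_{p(\ga)}\longrightarrow\nu_y\otimes\lambda\quad\text{vaguely on }U_y\times Z .
\end{equation}
Then
$$\lim_{T\to\infty}e^{-T}\#\{\Delta\ga:\Ht(\ga)\le T\}=\sk(y,\Delta)\,\lambda(Z)\in(0,\infty].$$
If this limit is finite, then $e^{-T}\sum_{\Delta\ga:\,\Ht(\ga)\le T}D_{p(\ga)}\to\sk(y,\Delta)\,\lambda$ weakly.
\end{thm}
\begin{proof}
Take $E,E',T_0$ as in Lemma \ref{far}. Choose a continuous $\Delta$-invariant $f:U_y\to[0,1]$ which equals $1$ on $E'$ and has compact support modulo $\Delta$. Then $\varrho f\in C_c(U_y)$. For $\psi\in C(Z)$, \eqref{vague} gives
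$$e^{-T}\sum_{\Delta\ga:\,\Ht(\ga)\le T}f(\ga)\psi(p(\ga))=e^{-T}\sum_{\ga:\,\Ht(\ga)\le T}(\varrho f)(\ga)\psi(p(\ga))\longrightarrow\nu_y(\varrho f)\lambda(\psi).$$
As $E$ exhausts $\La_y$, we have $\nu_y(\varrho f)\to\sk(y,\Delta)$. Taking $\psi=1$ settles the case $\sk(y,\Delta)=\infty$.

Suppose that $\sk(y,\Delta)<\infty$. The cosets with $f(\ga)\neq1$ lie in $\Ga-\Delta E'$. Split them according to whether $h(y\ga)\le T_0$. By Proposition \ref{upper} and Lemma \ref{far}, the number of those with $\Ht(\ga)\le T$ is at most
$$Ce^{T_0}\sk(y,\Delta)+Ce^{T+C_0}\int_{\La_y-\Delta E}\varrho\,d\nu_y .$$
Divide by $e^T$ and let $T\to\infty$. The remaining integral tends to $0$ as $E$ exhausts $\La_y$, and the theorem follows.
\end{proof}

\section{Counting in linear representations}\label{sec.lin}
Let $V$ be irreducible with highest weight $0\ne\chi\in\fa_\theta^*$. If $V^\chi=\R\mathsf e$ is a line, define $\iota:\F\to\mathbb P(V)$ by $\iota(gP_\theta)=\R\,\mathsf ew_0g^{-1}$. Then $\iota(g\xi)=\iota(\xi)g^{-1}$, and $\iota(\xi_{\ga^{-1}})=\R\,\mathsf el_\ga$ for all but finitely many $\ga\in\Ga$. Since distinct points of $\La$ are in general position, Lemma \ref{basic}(1) shows that for $\xi,\eta\in\La$ and $0\ne w\in\iota(\xi)$,
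\begin{equation}\label{trans}
|w|_\eta>0\iff\eta\ne\xi .
\end{equation}
Theorem \ref{m2} is a special case of the following.

\begin{thm}\label{lin}
Let $\Ga$ be Zariski dense and $\theta$-transverse, and suppose that $\varphi=\delta\chi$ is critical with finite BMS measure. Let $v\in V-\{0\}$.
\begin{enumerate}
\item We have $T^{-\delta}\#\{w\in v\Ga:\|w\|\le T\}\to\sk_\Ga(v)/|m_\varphi|$.
\item Suppose $\dim V^\chi=1$ and let $\|\cdot\|'$ be any norm on $V$. Put $n(\eta)=\|w\|'/\|w\|$ for $0\ne w\in\iota(\eta)$, and $\lambda=|m_\varphi|^{-1}\iota_*(n^{-\delta}\bar\nu)$. The total mass of
$$T^{-\delta}\sum_{w\in v\Ga,\ \|w\|'\le T}D_{\R w}$$
tends to $\sk_\Ga(v)\lambda(\mathbb P(V))$. If $\sk_\Ga(v)<\infty$, these measures converge weakly to $\sk_\Ga(v)\lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
We use Theorem \ref{transfer} with $m=1$, $s_1=\delta$, $y=v$ and $\Delta=\Ga_v$. For (2), let $\Ht(\ga)=\delta\log\|v\ga\|'$ and $p(\ga)=\R v\ga$. As all norms on $V$ are equivalent, $\Ht(\ga)\ge h(v\ga)-C_0$.

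Let $\ga\to\infty$ within a compact subset of $U_v$. Then $|v|_{\xi_\ga}$ is eventually bounded below. By Lemma \ref{basic}(3), the distance from $p(\ga)$ to $\iota(\xi_{\ga^{-1}})$ tends to $0$, and
$$\Ht(\ga)=\varphi(\mu(\ga))+\tau(\xi_\ga,\xi_{\ga^{-1}})+o(1),\qquad\tau(\xi,\eta):=h(v,\xi)+\delta\log n(\eta).$$
Use a partition of unity on whose pieces $\tau$ is nearly constant, and apply Theorem \ref{eq1} on each piece with $T-\tau$ in place of $T$. This shows that
$$e^{-T}\sum_{\Ht(\ga)\le T}D_\ga\otimes D_{\ga^{-1}}\to|m_\varphi|^{-1}e^{-\tau}\,\nu\otimes\bar\nu=|m_\varphi|^{-1}\,\nu_v\otimes n^{-\delta}\bar\nu$$
vaguely on $U_v\times\Gb$. Hence \eqref{vague} holds, and (2) follows on replacing $T$ by $\delta\log T$. For (1), take $Z$ to be a point and $\Ht(\ga)=\delta\log\|v\ga\|$. The same argument applies with $n=1$, since $\|\pr(vk_\ga)l_\ga\|=|v|_{\xi_\ga}$.
\end{proof}

\begin{Ex}\label{cusp}
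Let $\Ga$ be relatively $\theta$-Anosov, $\dim V^\chi=1$, and $0\neq v\in\iota(\xi)$ for a parabolic point $\xi\in\La$. By \eqref{trans}, $\La_v=\La-\{\xi\}$. The stabilizer of $\xi$ acts cocompactly on this set. It sends $v$ to $\pm v$, because the cocycle $\varphi\circ\ii\circ\beta$ vanishes at the fixed point of a parabolic or elliptic element \cite[Section 2]{BCZZ}. Hence $\sk_\Ga(v)<\infty$.
\end{Ex}

\section{Counting in affine symmetric spaces}\label{sec.sym}
\subsection*{Symmetric subgroups}
We refer to \cite{Ro} and \cite[Chapter 7]{Sch} for the structure theory. Choose $K$ to be $\sigma$-stable, with Cartan decomposition $\fg=\mathfrak k\oplus\mathfrak p$. Let $\fb\neq0$ be a maximal abelian subspace of $\{X\in\mathfrak p:\sigma X=-X\}$, and let $\fa\supset\fb$ be maximal abelian in $\mathfrak p$. Then $\fa$ is $\sigma$-stable and $\pi=(1-\sigma)/2$ on $\fa$. Choose a closed Weyl chamber $\fb^+$ for the roots of $\fb$ in $\fg$, and a chamber $\fa^+\supset\fb^+$. Put $\theta=\theta_H$. Since $-\fb^+$ is $K$-conjugate to $\fb^+$, we have $\ii\theta=\theta$. There is a finite set $\mathcal W\subset N_K(\fb)$ such that $G=H\mathcal W\exp(\fb^+)K$, and such that the open $(H,P_\theta)$-double cosets are the $HwP_\theta$ with $w\in\mathcal W$.

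The roots of $\fa$ which vanish on $\fb$ are those in the span of $\Pi-\theta$, so $\fb\subset\fa_\theta$. As $-\sigma$ is the identity on $\fb$, it permutes these roots, and it also permutes the roots which are positive on $\op{int}\fb^+$. Therefore
\begin{equation}\label{sig}
-\sigma(\fa_\theta^+)=\fa_\theta^+,\qquad\pi(\fa^+)=\fb^+,\qquad\alpha\circ\pi\ge\alpha/2\ \text{ on }\fa^+\quad(\alpha\in\theta).
\end{equation}

For $\alpha\in\theta$, let $\tau_\alpha$ be an irreducible representation whose highest weight $\omega_\alpha$ is a positive multiple of the fundamental weight of $\alpha$ and has multiplicity one \cite{Ti}. We realize it on row vectors, with $\tau_\alpha(K)$ orthogonal, $\tau_\alpha(A)$ diagonal, and the first basis vector $\mathsf e$ of weight $\omega_\alpha$. Let $V_\alpha$ be the space of square matrices of the same size, with the Hilbert-Schmidt norm and the action
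$$X\cdot g=\tau_\alpha(\sigma(g))^{-1}X\tau_\alpha(g).$$
This is the tensor product of $\tau_\alpha$ with an irreducible representation on columns, in which $\mathsf e^t$ has the extremal weight $-\omega_\alpha\circ\sigma$. By \eqref{sig}, this weight is dominant and lies in $\fa_\theta^*$, so it is the highest one. Thus $V_\alpha$ has the leading weight
$$\chi_\alpha=\omega_\alpha-\omega_\alpha\circ\sigma=2\omega_\alpha\circ\pi,$$
and $\pr$ is the orthogonal projection to the $(1,1)$ entry. The forms $\chi_\alpha$ span the space $\fb^*$ of linear forms which factor through $\pi$. For $x=Hg$, put
$$y_\alpha(x)=\tau_\alpha(\sigma(g)^{-1}g),\qquad y(x)=(y_\alpha(x))_{\alpha\in\theta}.$$
The map $x\mapsto y(x)$ is $G$-equivariant.

\begin{lem}\label{polar}
Let $x\in H\ba G$.
\begin{enumerate}
\item $\log|y_\alpha(x)|=\chi_\alpha(b(x))$ for all $\alpha\in\theta$.
\item $\F_{y(x)}=\F_x$.
\item There is a continuous map $b(x,\cdot):\F_x\to\fb$ with $\log|y_\alpha(x)|_\xi=\chi_\alpha(b(x,\xi))$ for all $\alpha\in\theta$. If $\min_{\alpha\in\theta}\alpha(\mu(g))\to\infty$ and $\xi_g$ stays in a compact subset of $\F_x$, then
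$$b(xg)=\pi(\mu(g))+b(x,\xi_g)+o(1).$$
\end{enumerate}
\end{lem}
\begin{proof}
Write $x=Hw\exp(b)k$ with $b=b(x)$. The element $m_w=\sigma(w)^{-1}w\in K$ centralizes $\fb$, so it sends $\mathsf e$ to $\pm\mathsf e$. Also
\begin{equation}\label{ymat}
y_\alpha(x)=\tau_\alpha\big(\sigma(k)^{-1}m_w\exp(2b)k\big).
\end{equation}
Each $|y_\alpha(x)|_\xi$ is at most the operator norm $e^{2\omega_\alpha(b)}$ of this matrix, with equality at $\xi=k^{-1}P_\theta$. This proves (1).

For (2), we may assume by equivariance that $x=H$. Then $gP_\theta\in\F_{y(x)}$ if and only if the $(1,1)$ entry of $\tau_\alpha(\sigma(g)^{-1}g)$ is non-zero for each $\alpha\in\theta$. This holds for $g\in H\mathcal W$, so $\F_x\subset\F_{y(x)}$. Conversely, these entries are non-zero exactly when $\sigma(g)^{-1}g$ lies in the open Bruhat cell $\sigma(P_\theta)P_\theta$. In that case $\mathfrak q=\op{Lie}(gP_\theta g^{-1})$ satisfies $\mathfrak q+\sigma\mathfrak q=\fg$. Since $\sigma\mathfrak q\subset\mathfrak q+\fh$, the set $HgP_\theta$ is open.

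For $g$ as in (3), part (1) and Lemma \ref{basic}(3) give
$$\chi_\alpha\big(b(xg)-\pi(\mu(g))\big)=\log|y_\alpha(x)|_{\xi_g}+o(1)\qquad(\alpha\in\theta).$$
The map $(\chi_\alpha)_{\alpha\in\theta}$ is injective on $\fb$. Taking $g=k\exp(tv)$ with $v\in\op{int}\fb^+$ shows that the limit $b(x,\xi)$ of the introduction exists and has the stated property. The rest follows from the same formula.
\end{proof}

Consequently, if $\varphi=\sum_\alpha s_\alpha\chi_\alpha\in\fb^*$ is critical, then $h(y(x))=\varphi(b(x))$ and $h(y(x),\xi)=\varphi(b(x,\xi))$. We write $U_x$ and $\nu_x$ for $U_{y(x)}$ and $\nu_{y(x)}$, and put $\sk_{\Ga,\varphi}(x)=\sk(y(x),\Ga_x)$.

Define the angular part of $x=Hg$ by $p(x)=\xi_{g^{-1}\sigma(g)}\in\F$. If $x=Hw\exp(b)k$ with $b\in\op{int}\fb^+$, then $p(x)=k^{-1}w_0P_\theta$. As $\ga\to\infty$ in a compact subset of $U_x$,
\begin{equation}\label{ang}
d(p(x\ga),\xi_{\ga^{-1}})\to0 .
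\end{equation}
Indeed, write $x\ga=Hw\exp(b)k$. Then $\alpha(b)\to\infty$ for $\alpha\in\theta$, by \eqref{sig} and Lemma \ref{polar}(3). So by \eqref{ymat}, the normalized matrix $y_\alpha(x\ga)$ is close to a rank one matrix with row space $\R\,\mathsf e\tau_\alpha(k)$. By Lemma \ref{basic}(3), it is also close to one with row space $\R\,\mathsf e\tau_\alpha(l_\ga)$. These lines, for $\alpha\in\theta$, embed $\F$ in a product of projective spaces, and \eqref{ang} follows.

\subsection*{The critical form of least norm}
\begin{lem}\label{least}
Let $\Ga$ be $\theta$-Anosov. There is a unique critical form $\varphi\in\fb^*$ of least norm. With $\delta=\|\varphi\|$, the vector $u_0=\delta\,\pi(u_\varphi)$ is a unit vector in $\fb^+$, and $\varphi=\delta\langle u_0,\cdot\rangle$.
\end{lem}
\begin{proof}
By \eqref{sig} and the Anosov property, a large multiple of $\alpha\circ\pi$ lies in $\mathcal D$ for $\alpha\in\theta$. So $\mathcal D\cap\fb^*$ is a non-empty closed convex set which does not contain $0$. Its point $\varphi$ of least norm is critical, since otherwise it could be scaled down. If $\eta\in\fb^*$ and $\eta(\pi(u_\varphi))=\eta(u_\varphi)>0$, then $\varphi+t\eta\in\mathcal D$ for small $t>0$ by Theorem \ref{hyp}, and hence $\langle\varphi,\eta\rangle\ge0$. Therefore $\varphi$ is a positive multiple of $\langle\pi(u_\varphi),\cdot\rangle$. The normalization follows from $\varphi(u_\varphi)=1$, and $u_0\in\fb^+$ by \eqref{sig}.
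\end{proof}

When $\fb\ne\fa_\theta$, the condition $\|b(x\ga)\|\le T$ does not bound $z_\ga/\sqrt T$ in \eqref{tz}. We therefore need the following estimate.

\begin{lem}\label{gauss}
Let $\Ga$ be $\theta$-Anosov and $\varphi\in\mathcal Q$. There are $c,C>0$ such that for all large $T$ and all $L>0$,
$$\#\{\ga:t_\ga\le T-L\}+\#\{\ga:t_\ga\le T,\ \|z_\ga\|\ge L\sqrt T\}\le Ce^{T-cL}.$$
\end{lem}
\begin{proof}
We first claim that, uniformly for $\varphi'\in\mathcal Q$ near $\varphi$ and $t\in\R$,
\begin{equation}\label{unif}
\#\{\ga\in\Ga:\varphi'(\mu(\ga))\le t\}\le Ce^t .
\end{equation}
Apply Proposition \ref{upper} to the spaces of square matrices with the actions $X\mapsto X\tau_\alpha(g)$, for $\alpha\in\theta$. Their leading weights $\omega_\alpha$ form a basis of $\fa_\theta^*$. Take $y_\alpha=\op{Id}$, $\Delta=\{e\}$, and the coefficients $s_\alpha$ of $\varphi'$ in this basis. Then $|y_\alpha|_\xi=1$ for all $\xi$, so $\nu_y=\nu_{\varphi'}$, and $h(y\ga)=\varphi'(\mu(\ga))$ by Lemma \ref{basic}(2). This gives \eqref{unif} with $C=5e^{R'}\#S/c_1$. For $\varphi'$ near $\varphi$, the number $R'$ is bounded. So is $\#S$, since $\varphi>0$ on $\mathcal L_\theta-\{0\}$. Finally $c_1$ is bounded below, since $\nu_{\varphi'}\to\nu_\varphi$ as $\varphi'\to\varphi$ and $\nu_\varphi$ has full support. This proves \eqref{unif}, and it bounds the first term.

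Let $\eta\in\fa_\theta^*$ satisfy $\eta(u_\varphi)=0$. Since $\eta$ is tangent and $\varphi$ is transverse to the smooth hypersurface $\mathcal Q$ at $\varphi$, for large $T$ there is a form
$$\varphi'=(1+O(T^{-1}))\varphi-T^{-1/2}\eta\in\mathcal Q .$$
If $t_\ga\le T$ and $\eta(z_\ga)\ge L\sqrt T$, then $\varphi'(\mu(\ga))\le T-L+O(1)$. By \eqref{unif}, there are $O(e^{T-L})$ such $\ga$. Apply this to $\pm\eta$, with $\eta$ running over a basis of the annihilator of $u_\varphi$.
\end{proof}

\subsection*{Counting and equidistribution}
Theorem \ref{m1} is case (2) of the following.

\begin{thm}\label{sym}
Let $\Ga$ be Zariski dense and $\theta=\theta_H$. Consider one of the following cases.
\begin{enumerate}
\item $\Ga$ is $\theta$-transverse, $\varphi\in\fb^*$ is critical with finite BMS measure, $F=\varphi$, and $c=|m_\varphi|^{-1}$.
\item $\Ga$ is $\theta$-Anosov, $\varphi$ and $\delta$ are as in Lemma \ref{least}, $F=\delta\|\cdot\|$, and $c=\int_{\fa_0}e^{-\delta^2\|\pi z\|^2/2}J(z)\,dz$.
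\end{enumerate}
For every $x\in H\ba G$, the total mass of
$$e^{-T}\sum_{x'\in x\Ga,\ F(b(x'))\le T}D_{p(x')}$$
tends to $c\,\sk_{\Ga,\varphi}(x)$. If this is finite, the measures converge weakly to $c\,\sk_{\Ga,\varphi}(x)\,\bar\nu$.
\end{thm}
\begin{proof}
Let $\Delta=\Ga_x$ and $\Ht(\ga)=F(b(x\ga))$. In both cases $F\ge\varphi$ on $\fb$, so $\Ht(\ga)\ge h(y(x)\ga)$. By Theorem \ref{transfer} and \eqref{ang}, it suffices to show that for $f\in C_c(U_x\times\Gb)$,
\begin{equation}\label{goal}
e^{-T}\sum_{\Ht(\ga)\le T}f(\ga,\ga^{-1})\to c\int f\,d\nu_x\,d\bar\nu .
\end{equation}
Put $b_\ga=b(x,\xi_\ga)$. Apart from finitely many $\ga$, it is defined and bounded on the support of $f$, and there
$$\Ht(\ga)=F\big(\pi(\mu(\ga))+b_\ga\big)+o(1)$$
by Lemma \ref{polar}(3). In case (1), \eqref{goal} now follows from Theorem \ref{eq1}, as in the proof of Theorem \ref{lin}.

Consider case (2). The terms of \eqref{goal} satisfy $t_\ga\le T+O_f(1)$. By Lemma \ref{gauss}, for large $L$ we may restrict the sum to
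$$|t_\ga-T|\le L,\qquad\|z_\ga\|\le L\sqrt T,$$
at the cost of an error $O_f(e^{-c'L})$ with $c'>0$. By Lemma \ref{least}, we have $\pi(\mu(\ga))=\delta^{-1}t_\ga u_0+\pi z_\ga$, and $\pi z_\ga\perp u_0$. Let $b_\ga^\perp$ be the component of $b_\ga$ orthogonal to $u_0$. Uniformly in the restricted range, as $T\to\infty$,
\begin{align*}
\Ht(\ga)&=\Big((t_\ga+\varphi(b_\ga))^2+\delta^2\|\pi z_\ga+b_\ga^\perp\|^2\Big)^{1/2}+o(1)\\
&=t_\ga+\varphi(b_\ga)+\tfrac{\delta^2}{2}\big\|\pi z_\ga/\sqrt T\big\|^2+o(1).
\end{align*}
Apply Theorem \ref{eq2} to the region
$$t+\varphi(b(x,\xi))+\tfrac{\delta^2}2\|\pi z\|^2\le0,\qquad|t|\le L,\quad\|z\|\le L,$$
whose boundary is null for the limit measure, and then let $L\to\infty$. The integral of $e^t\,dt$ becomes $e^{-\varphi(b(x,\xi))}e^{-\delta^2\|\pi z\|^2/2}$. This gives \eqref{goal}.
\end{proof}

\begin{rmk}\label{poly}
In the setting of \cite[Theorem 1.10]{ELO} we have $\theta=\Pi$, and the proof there shows that uniform properness makes $\{\Ga h:h\in H,\ hP\in\La\}$ compact in $\Ga\ba G$. Suppose that this set contains a point $\Ga h$, and that there is $0\neq a\in\fa\cap\fh$. The set is invariant under $\exp(\R a)$, so there are $\ga_n=h\exp(na)g_n\in\Ga$ with $g_n$ bounded. Then $a$ is regular, say $a\in\op{Ad}_w\op{int}\fa^+$, and $hwP\in\La$. As $hwP$ is equal to $hP$ or in general position with it, $a\in\pm\op{int}\fa^+$. This contradicts \eqref{sig}, because $\pi(a)=0$. So if $r_0<r$, the set is empty and the constant in that theorem is zero.
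\end{rmk}

\section{Finiteness of the skinning constant}\label{sec.fin}
\subsection*{Almost every orbit}
We use the notation of Section \ref{sec.sk}.

\begin{prop}\label{klt}
Suppose that $\dim V_j^{\chi_j}=1$ and $s_j\ge0$ for all $j$, and that $\varphi=\sum s_j\chi_j$ is small. Then for every $y\in\mathcal Y$,
$$I(y):=\int_K\prod_j|y_j|_{kP_\theta}^{-s_j}\,dk<\infty .$$
\end{prop}
\begin{proof}
Increasing the $s_j$ slightly, we may assume that they are rational; criticality of $\varphi$ plays no role here. Passing to a finite cover, we may assume that the complexification $G_\C$ is simply connected. Let $B\subset P_\C$ be a Borel subgroup and $X=G_\C/B$. The polynomial $f_j(g)=\pr(y_jg)$ transforms under $B$ by the character $\chi_j$. So it is a non-zero section of the corresponding line bundle $L_j$ on $X$.

We claim that the pair $(X,\sum s_j\op{div}f_j)$ is Kawamata log terminal (klt); see also \cite{Sm}. The tuples in $\prod_j\mathbb P(H^0(X,L_j))$ for which this fails form a $G_\C$-invariant set, which is closed by semicontinuity \cite{DK}. If it were non-empty, it would contain a $B$-fixed point by Borel's theorem. The divisor at such a point is $\sum_\alpha\varphi(\alpha^\vee)D_\alpha$, where the $D_\alpha$ are the Schubert divisors. But an effective $B$-stable $\mathbb Q$-divisor on $X$ with all coefficients less than $1$ is klt, by Pasquier's theorem \cite{Pa}. This proves the claim. As $G_\C\to X$ is smooth, $(G_\C,\sum s_j\op{div}f_j)$ is klt as well.

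Take a log resolution of $(G_\C,\sum\op{div}f_j)$ defined over $\R$. Near each of its real points, the pullback of $\prod|f_j|^{-s_j}dg$ is a bounded multiple of $\prod_i|t_i|^{a_i}dt_i$ in suitable real coordinates. The klt property says that all $a_i>-1$. The resolution is proper and is an isomorphism off a null set, so $\prod|f_j|^{-s_j}$ is locally integrable on $G$. Since $|f_j(k\exp(a)n)|=e^{\chi_j(a)}|y_j|_{kP_\theta}$, the Iwasawa decomposition gives $I(y)<\infty$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{m3}.}
In the linear case $s_1=\delta>0$. In the symmetric case $u_0\in\fb^+\subset\fa_\theta^+$, so $\varphi=\delta\langle u_0,\cdot\rangle$ is a non-negative combination of the $\omega_\alpha$. As $\varphi=\varphi\circ\pi$, it is also a non-negative combination of the $\chi_\alpha$. Thus Proposition \ref{klt} applies in both cases. By Fubini's theorem,
$$\int_K\nu_{yk}(\La_{yk})\,dk\le\int_\La\int_K\prod_j|y_j|_{k\xi}^{-s_j}\,dk\,d\nu(\xi)=I(y)<\infty .$$
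The skinning constant of $yk$ is at most $\nu_{yk}(\La_{yk})$, so it is finite for almost every $k$.

Now let $\Ga$ be a Zariski dense Hitchin group with $n\ge3$; it is Borel Anosov. Every simple root $\alpha_i$ is critical, by Potrie-Sambarino \cite{PS}. The $i$-th fundamental weight $\varpi_i$ is a combination of all the simple roots with positive coefficients, whose sum is $i(n-i)/2\ge1$. By strict convexity (Theorem \ref{hyp} for $\theta=\Pi$), $\varpi_i$ lies in the interior of $\mathcal D$, so its abscissa of convergence is less than $1$. Write $\varphi=\sum c_i\varpi_i$, where $c_i\ge0$. If some $c_i\ge1$, then $\varphi\ge\varpi_i$ on $\fa^+$, and $\varphi$ could not be critical. Hence $\varphi$ is small. \qed

\subsection*{Orbit points away from the limit set}
\begin{prop}\label{crit}
In the setting of Theorem \ref{m2}, let $\Ga$ be $\theta$-Anosov and $\dim V^\chi=1$. Suppose that $v\Ga$ has finitely many points in each ball. Let $\mathcal R_\e$ be the set of $w\in v\Ga$ whose line is at distance at least $\e$ from $\iota(\La)$ in $\mathbb P(V)$. For all sufficiently small $\e>0$,
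$$\sk_\Ga(v)<\infty\iff\sum_{w\in\mathcal R_\e}\|w\|^{-\delta}<\infty .$$
\end{prop}
\begin{proof}
By Lemmas \ref{basic}(3) and \ref{ball}, if $d(\xi_g,O(w))<\e_0$ and $g\in\Ga$ is outside a finite set independent of $w$, then $wg\notin\mathcal R_\e$. By \eqref{alt}, the shadows $O_\ga$ with $v\ga\in\mathcal R_\e$ therefore have bounded overlap. Unfolding as in Proposition \ref{upper} gives $\sum_{w\in\mathcal R_\e}|w|^{-\delta}\ll\sk_\Ga(v)$.

For the converse, let $\xi\in\La$, and let $g_n^{-1}\to\xi$ along a geodesic ray from $e$ in the hyperbolic group $\Ga$. Along a subsequence, $g_n\xi\to a$ and $g_n\to a'$. The distance $d(a,a')$ is bounded below independently of $\xi$, since a geodesic through $e$ joins these points. By \eqref{trans}, there is $0<\eta<1$, independent of $\xi$, with $|w|_{a'}\ge3\eta|w|$ for $w\in\iota(a)$.

Call a pair $(w,\ga)$ \emph{aligned} if $\ga=e$ or $|w|_{\xi_\ga}\ge\eta|w|$. By \eqref{trans}, if $\R w$ is close enough to $\iota(\xi)$, then all $\ga$ aligned with $w$ lie in a fixed compact set $E_\xi\subset\Gb-\{\xi\}$. Fix $g=g_n$ with $n$ so large that $\eta e^{\chi(\mu(g))}>1$, and that $|w'|_{\xi_{g\ga}}\ge2\eta|w'|$ for all $w'\in\iota(g\xi)$ and $\ga\in\Ga\cap E_\xi$. This is possible by the convergence property. By continuity, for $\R w$ in a neighborhood of $\iota(\xi)$ and $(w,\ga)$ aligned, we have $|wg^{-1}|_{\xi_{g\ga}}\ge\eta|wg^{-1}|$. So $(wg^{-1},g\ga)$ is aligned. The case $\ga=e$ and Lemma \ref{basic}(2) also give $|wg^{-1}|<|w|$. For small $\e$, these neighborhoods cover the $\e$-neighborhood of $\iota(\La)$.

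Given $w_1\in v\Ga$, choose an aligned pair $(w,\ga)$ with $w\ga=w_1$ and $|w|$ minimal. By the last paragraph, $w\in\mathcal R_\e$. Also $|w_1|\ge\eta e^{\chi(\mu(\ga))}|w|$. Hence \eqref{unif}, whose proof applies to any $\theta$-Anosov group, gives
$$\#\{w_1\in v\Ga:|w_1|\le T\}\ll T^\delta\sum_{w\in\mathcal R_\e}|w|^{-\delta}.$$
If the sum converges, then $\sk_\Ga(v)<\infty$ by Theorem \ref{m2}.
\end{proof}

\subsection*{Discrete orbits of arbitrarily fast growth}
\mbox{}

\noindent{\bf Proof of Theorem \ref{m4}.}
Let $\rho_1,\rho_2$ be discrete faithful representations in $\PSL_2(\R)$ of the fundamental group of a closed orientable surface of genus at least $2$. Choose them to induce opposite orientations and not to be conjugate in $\op{PGL}_2(\R)$. The image $\Ga$ of $(\rho_1,\rho_2)$ is Zariski dense and Borel Anosov. Write $\ga=(\ga_1,\ga_2)$, let $d$ now denote the distance in $\mathbb H^2$, and let $o$ be its base point. There is an orientation reversing bi-Lipschitz homeomorphism $\Psi$ of $\mathbb H^2$ with $\Psi\ga_1=\ga_2\Psi$ for all $\ga$. Conjugating $\rho_2$, we may assume that $\Psi o=o$.

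Identify $H\ba G$ with $\PSL_2(\R)$ by $H(g_1,g_2)\mapsto g_1^{-1}g_2$. Then $\|b(x\ga)\|$ is a fixed multiple of
$$d(\ga_1o,x\ga_2o)=d(z,x\Psi z),\qquad z=\ga_1o .$$
We will choose $x$ so that the displacement of $x\Psi$ tends to infinity, but very slowly along one ray.

Put $E(\ga)=d(o,\ga_2o)-d(o,\ga_1o)$. By Thurston's theorem \cite[Theorem 3.1]{Th}, some $g_+\in\Ga$ has strictly larger translation length under $\rho_2$ than under $\rho_1$, and some $g_-\in\Ga$ has strictly smaller. After passing to powers, they generate a Schottky group. Then there is $C$ with $|E(ww')-E(w)-E(w')|\le C$ for all positive words $w,w'$ in $g_+,g_-$. Passing to further powers, we get $\pm E(g_\pm)\ge C+1$. So appending $g_\pm$ to a positive word changes $\pm E$ by an amount in $[1,C']$, for some $C'$.

Let $T_n\to\infty$ be non-decreasing, with $T_0=0$ and $T_{n+1}-T_n\le1$. Choose it to grow so slowly that $\#\{n:T_n\le T\}\ge f(T^2)$ for all large $T$. Let $\ga^{(0)}=e$. Put $\ga^{(n+1)}=\ga^{(n)}g_+$ if $E(\ga^{(n)})<T_n$, and $\ga^{(n+1)}=\ga^{(n)}g_-$ otherwise. By induction, $|E(\ga^{(n)})-T_n|\le C'+1$. The sequence
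$$\dots,\ g_+^{-2},\ g_+^{-1},\ e,\ \ga^{(1)},\ \ga^{(2)},\ \dots$$
is a quasi-geodesic, and $E\to+\infty$ at both of its ends. Its images under the two orbit maps stay at bounded distance from oriented unit speed geodesics $c_1$ and $c_2$. Let $x\in\PSL_2(\R)$ satisfy $xc_2(t)=c_1(t)$ for all $t$, and put $\Phi=x\Psi$. For $\ga$ in this sequence,
\begin{equation}\label{disp}
d(\ga_1o,\Phi\ga_1o)=|E(\ga)|+O(1).
\end{equation}
Hence $d(z,\Phi z)\to\infty$ as $z\to\infty$ within any bounded neighborhood of $c_1$.

The curve $\Phi(c_1)$ is at bounded Hausdorff distance from $c_1$ and has the same direction, while $\Phi$ is bi-Lipschitz and reverses orientation. So if $d(z,c_1)$ is large, then $z$ and $\Phi z$ lie on opposite sides of $c_1$, and $d(z,\Phi z)\ge d(z,c_1)$. It follows that $d(z,\Phi z)\to\infty$ as $z\to\infty$ in $\mathbb H^2$.

Thus $\ga\mapsto x\ga$ is a proper map. The counting function is therefore finite, and $\Ga_x$ is finite, hence trivial. By \eqref{disp}, the points $x\ga^{(n)}$, which are distinct, satisfy $\|b(x\ga^{(n)})\|\ll T_n+1$. For large $T$, the ball of radius $T$ then contains all those with $T_n\le\sqrt T$, and there are at least $f(T)$ of these. \qed

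\end{document}
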